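\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\C P}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{The chord conjecture for fillable contact manifolds with a positive loop}
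\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnol'd's chord conjecture for every strongly fillable contact manifold that admits a positive loop of contactomorphisms, with a sharp bound on the shortest chord. No topological condition is imposed on the filling or on the Legendrian. The proof measures holomorphic disks with the cutoff Liouville form of Kwon--Oba and McLean--Ritter and counts them modulo two. As an application, the conjecture holds for all contact forms on every closed contact manifold that admits a periodic Reeb flow, as Shelukhin expected.
\end{abstract}

\maketitle

\section{Introduction}

The chord conjecture, which goes back to Arnol'd \cite{Arn}, asserts that every closed Legendrian submanifold $K$ of a closed contact manifold $Y$ has a Reeb chord for every contact form. A Reeb chord of length $T>0$ is a Reeb trajectory $[0,T]\to Y$ whose endpoints, possibly equal, lie on $K$. Mohnke \cite{Moh} proved the conjecture for boundaries of subcritical Stein domains, and Hutchings--Taubes \cite{HT} proved it in dimension three. Further cases come from the Floer theory of fillings, see e.g.\ \cite{Ci,Rit,Zho,BCS}.

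Recently Shelukhin \cite{She} showed that chords can be obtained by combining a positive loop of contactomorphisms with rigidity of the symplectization. In particular, he proved the conjecture for a prequantization bundle if it is Liouville fillable, if its base is symplectically aspherical, or if its base is monotone with minimal Chern number at least two. For a general prequantization bundle he proved it for relatively spin Legendrians. He also stated the expectation that his theorem extends to all contact manifolds with periodic Reeb flow. The aim of this article is to prove this extension, with no condition on the Legendrian.

Let $(Y,\xi)$ be a closed connected cooriented contact manifold of dimension at least three. Contact forms are taken to respect the coorientation. A smooth path $\psi=\{\psi_\tau\}_{\tau\in[0,1]}$ of contactomorphisms with $\psi_0=\psi_1=\mathrm{id}$ is a \emph{positive loop} if its contact Hamiltonian $h_\tau=\alpha(\partial_\tau\psi_\tau)\circ\psi_\tau^{-1}$ is positive for one, and hence every, contact form $\alpha$. The loop need not be contractible. We put
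\[
\ell_\alpha(\psi)=\int_0^1\max_Y h_\tau\,d\tau .
\]

\begin{theorem}\label{thm: main}
Suppose that $(Y,\xi)$ is strongly fillable and admits a positive loop $\psi$. Then, for every contact form $\alpha$, every non-empty closed Legendrian submanifold of $Y$ has a Reeb chord of length at most $\ell_\alpha(\psi)$.
\end{theorem}

\begin{corollary}\label{cor: periodic}
Suppose that $(Y,\xi)$ has a contact form $\alpha_0$ whose Reeb flow is $T_0$-periodic. Then, for every smooth function $c\colon Y\to(0,\infty)$, every non-empty closed Legendrian submanifold has a Reeb chord for $c\,\alpha_0$ of length at most $T_0\max c$.
\end{corollary}

Both bounds are attained; see Example \ref{ex: sharp}.

The proof starts from Mohnke's construction. A Legendrian without short chords gives a closed Lagrangian $L$ in the symplectization whose Liouville periods are the multiples of a large number $A$. When the filling is exact, the continuation method of Gromov \cite{Gro}, in the quantitative form of \cite{Pol,Che,Oh}, shows that a Hamiltonian of oscillation less than $A$ has a trajectory from $L$ to $L$. It also shows that the action of this trajectory lies, modulo $A$, between the extreme values of the Hamiltonian. This is impossible for a positive loop, since all its trajectories have action zero.

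In a non-exact filling the areas of disks, and with them the actions, are no longer determined modulo $A$. We overcome this with the idea that Kwon--Oba \cite{KO}, following McLean--Ritter \cite{MR}, used to construct transfer maps for non-exact domains. One cuts off the Liouville form so that it vanishes on the non-exact region. Its differential $\eta$ is then exact on the whole filling and is still non-negative on holomorphic curves. For us $\eta$ keeps spheres away from $L$, excludes disk bubbles, and bounds the action independently of cappings. See Lemma \ref{lem: cutoff} and Theorem \ref{thm: hamchord}.

Sphere bubbles remain, and they may be multiple covers of negative Chern number. Rational virtual counts are not available, because the moduli space of disks need not be orientable. In Section \ref{sec: chords} we therefore construct a global Kuranishi chart by the method of Abouzaid--McLean--Smith \cite{AMS,AMS2}, and count modulo two using the perturbations proposed by Fukaya--Ono and Parker and constructed by Bai--Xu \cite{BX}. Related charts for disks appear in \cite{HH,Rab}. The results we take from this theory are stated as Theorems \ref{thm: BX}, \ref{thm: gluing} and \ref{thm: smoothing}.

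Corollary \ref{cor: periodic} is deduced in Section \ref{sec: application}. It covers all prequantization bundles and all K-contact manifolds. There we also show that the symplectization of a strongly fillable contact manifold contains no closed exact Lagrangian.

\section{Holomorphic disks in convex symplectic domains}

\subsection{Convex symplectic domains}
A \emph{convex symplectic domain} is a compact symplectic manifold $(V,\omega)$ with a primitive $\lambda$ of $\omega$ near $\partial V$ whose Liouville vector field points outward. We call $(Y,\xi)$ \emph{strongly fillable} if it is the contact boundary of such a domain.

The \emph{symplectization} of $Y$ is $SY=(0,\infty)\times Y$ with the $1$-form $\lambda=r\alpha$. Another choice of $\alpha$ changes only the coordinate $r$. Until Section \ref{sec: reeb} we use the form $\alpha=\lambda|_{\partial V}$. Then the completion $\widehat V=V\cup([1,\infty)\times Y)$ contains the part $\{r>1-3\delta\}$ of $SY$ for some small $\delta>0$.

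\begin{example}\label{ex: periodic}
Suppose that $Y$ has a contact form with periodic Reeb flow. Then $Y$ is a prequantization of the symplectic orbifold $Y/S^1$. If the circle acts freely, the associated disk bundle is a non-exact convex symplectic domain bounded by $Y$. In general the disk bundle has orbifold points on its zero section. Niederkr\"uger--Pasquotto \cite{NP} resolved these and thereby showed that $Y$ has a smooth strong filling.
\end{example}

\begin{remark}\label{rem: integral}
We assume from now on that $\omega$ has integral periods. This is no restriction. The class $[\omega]$ lies in the kernel of $H^2(V;\R)\to H^2(Y;\R)$, which is a rational subspace whose elements are represented by closed forms supported in the interior. Adding a small form of this kind makes $[\omega]$ rational, and we then multiply $\omega$ and $\lambda$ by an integer.
\end{remark}

\subsection{Hamiltonian chords}\label{sec: action}
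Let $L\subset SY$ be a non-empty closed connected Lagrangian submanifold and let $A>0$. We call $L$ \emph{$A$-rational} if all periods of $\lambda|_L$ lie in $A\Z$. In this case $\lambda|_L=df$ for a function $f\colon L\to\R/A\Z$.

Let $H\colon[0,1]\times SY\to\R$ be compactly supported, and let $\varphi_\tau$ be its flow, with the convention $\omega(\cdot,X_H)=dH$. Set
\[
L_\tau=\varphi_\tau(L),\qquad E_-=\int_0^1\min_{L_\tau}H_\tau\,d\tau,\qquad E_+=\int_0^1\max_{L_\tau}H_\tau\,d\tau .
\]
A \emph{Hamiltonian chord} is a trajectory $x(\tau)=\varphi_\tau(x(0))$ with $x(0),x(1)\in L$. Its \emph{action} is
\begin{equation}\label{eq: action}
\cF(x)=f(x(1))-f(x(0))-F(1,x(0))\in\R/A\Z,
\end{equation}
where
\[
F(\tau,q)=\int_0^\tau\bigl(\lambda(X_{H_t})-H_t\bigr)(\varphi_t(q))\,dt .
\]
By Cartan's formula, the map $\iota(\tau,q)=\varphi_\tau(q)$ on $[0,1]\times L$ satisfies
\begin{equation}\label{eq: pullback}
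\iota^*\lambda=\lambda|_L+dF+(H_\tau\circ\varphi_\tau)\,d\tau .
\end{equation}

A dilation of $SY$, with the corresponding rescaling of $H$, multiplies $A$, $E_\pm$ and $\cF$ by the same constant. We may therefore place $L$ and the support of $H$ in $\{r>1\}\subset\widehat V$. Until the end of Section \ref{sec: hamchords} we fix such $L$ and $H$, where $L$ is $A$-rational and
\begin{equation}\label{eq: small}
E_+-E_-<A .
\end{equation}

\subsection{The cutoff Liouville form}
As in \cite[Section 3.2]{KO}, choose a smooth non-decreasing function $\phi$ with $\phi(r)=0$ for $r\le1-2\delta$ and $\phi(r)=r$ for $r\ge1-\delta$. The forms
\[
\theta=\phi(r)\alpha,\qquad \eta=d\theta
\]
extend by zero over $\widehat V$. On $\{r\ge1\}$ they agree with $\lambda$ and $\omega$. Fix an $\omega$-compatible almost complex structure $J$ which, on $\{r\ge1-2\delta\}$, preserves $\xi$ and sends $r\partial_r$ to the Reeb vector field.

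\begin{lemma}\label{lem: cutoff}
We have $\eta(v,Jv)\ge0$ for all $v\in T\widehat V$. Moreover:
\begin{enumerate}
\item every non-constant $J$-holomorphic sphere lies in $V$;
\item every non-constant $J$-holomorphic disk $u$ with boundary on some $L_\tau$ has $\int u^*\eta\ge A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both terms of $\eta=\phi'\,dr\wedge\alpha+\phi\,d\alpha$ are non-negative on complex lines. Hence a non-constant holomorphic sphere or disk that meets $\{r>1\}$ has positive $\eta$-area. By Stokes' theorem the $\eta$-area of a sphere is zero, and that of a disk is a period of $\lambda|_{L_\tau}$. These periods lie in $A\Z$ by \eqref{eq: pullback}.
\end{proof}

\subsection{Disks with moving boundary}
Let $D\subset\C$ be the closed unit disk. Identify $D\setminus\{\pm1\}$ holomorphically with the strip $\R\times[0,1]$, with coordinates $(s,t)$. Choose functions $\beta_\rho\colon\R\to[0,1]$, smooth in $(\rho,s)\in\R^2$, such that
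\begin{itemize}
\item $\beta_\rho(s)=0$ if $\rho\le0$ or $|s|\ge\rho+1$;
\item $\beta_\rho$ is non-decreasing for $s\le0$ and non-increasing for $s\ge0$;
\item $\beta_\rho(s)=1$ if $\rho\ge1$ and $|s|\le\rho$.
\end{itemize}
We view $\beta_\rho$ as a function on the side $\{t=0\}$ and extend it by zero to $\partial D$. Fix a point $x_0\in L$.

Let $\Sigma$ be a nodal curve obtained by attaching finitely many trees of spheres to interior points of $D$. We consider continuous maps $u\colon\Sigma\to\widehat V$, smooth on each component, with
\begin{equation}\label{eq: boundary}
u(1)=x_0,\qquad u(z)\in L_{\beta_\rho(z)}\quad\text{for }z\in\partial D .
\end{equation}
Such a map determines a loop $q(z)=\varphi_{\beta_\rho(z)}^{-1}(u(z))$ in $L$, and we require
\begin{equation}\label{eq: class}
\int_{\partial D}q^*\lambda=0,\qquad \int_\Sigma u^*(\omega-\eta)=0 .
\end{equation}
Both integrals are invariant under deformations of $(\rho,u)$, including the smoothing of nodes. Indeed, $\lambda|_L$ is closed, and $\omega-\eta$ is closed and vanishes near every $L_\tau$.

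\begin{definition}
A \emph{solution with parameter $\rho$} is a $J$-holomorphic map $u\colon\Sigma\to\widehat V$ that satisfies \eqref{eq: boundary} and \eqref{eq: class} and has at least three nodes on each constant sphere component.
\end{definition}

\begin{lemma}\label{lem: energy}
Every solution satisfies
\[
\int_\Sigma u^*\omega=\int_D u^*\eta=\int_\R H_{\beta_\rho(s)}(u(s,0))\,\beta_\rho'(s)\,ds\le E_+-E_- .
\]
In particular, the constant disk at $x_0$ is the only solution with $\rho=0$.
\end{lemma}

\begin{proof}
The equalities follow from \eqref{eq: class}, Stokes' theorem and \eqref{eq: pullback}. Splitting the last integral at $s=0$ bounds it by $\int_0^{\beta_\rho(0)}(\max_{L_\tau}H_\tau-\min_{L_\tau}H_\tau)\,d\tau$.
\end{proof}

\begin{lemma}\label{lem: gromov}
All solutions lie in a fixed compact subset of $\widehat V$. Every sequence of solutions with bounded parameters has a subsequence that Gromov converges to a solution.
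\end{lemma}

\begin{proof}
On $\{r>1\}$ we have $-d(dr\circ J)=\omega$, so $r\circ u$ is subharmonic there. This gives the first claim.

Extend $\beta_\rho$ smoothly to $\C$ with values in $[0,1]$, and put $\Theta_\rho(z,x)=(z,\varphi_{\beta_\rho(z)}(x))$. Under $\Theta_\rho^{-1}$, the graph of a solution becomes a stable disk in $\C\times\widehat V$ with boundary on the fixed Lagrangian $\partial D\times L$. It is holomorphic for $\Theta_\rho^*(i\oplus J)$. For bounded $\rho$, these structures are tamed on the relevant compact set by the sum of $\omega$ and a large area form on $\C$. The areas are bounded by Lemma \ref{lem: energy}, so Gromov compactness \cite{Fra} applies.

After applying $\Theta_\rho$ again, the limit consists of one graph over $D$, of $J$-holomorphic spheres, and of $J$-holomorphic disk bubbles, each with boundary on some $L_\tau$. The $\eta$-areas of the components are non-negative, and their sum is less than $A$ by \eqref{eq: small}. By Lemma \ref{lem: cutoff}(2), every disk bubble is constant. If there were one, stability would force a non-constant sphere to pass through a point of some $L_\tau$, contrary to Lemma \ref{lem: cutoff}(1). So all nodes are interior. Conditions \eqref{eq: boundary} and \eqref{eq: class} pass to the limit.
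\end{proof}

\subsection{Normally complex orbifolds}
For a real representation of a finite group $\Gamma$, we call the kernel of the averaging operator its \emph{moving part}. Let $\cE$ be a vector bundle over an effective orbifold. A \emph{normal complex structure} on $\cE$ assigns, in each chart and for each subgroup $\Gamma$ of the chart group, a $\Gamma$-invariant complex structure to the moving part of $\cE$ along the fixed locus of $\Gamma$. These structures must be compatible with inclusions of subgroups and with changes of charts. An orbifold is normally complex if its tangent bundle is. We use the following part of \cite[Theorem 1.1]{BX}, which requires no orientations.

\begin{theorem}[Bai--Xu]\label{thm: BX}
Let $\cU$ be a normally complex effective orbifold without boundary, let $\cE\to\cU$ be a normally complex vector bundle, and put $k=\dim\cU-\operatorname{rank}\cE$. There is a $C^0$-dense set of smooth sections with the following properties. The section is transverse to zero on the locus of trivial isotropy. Its zero set is stratified by smooth manifolds, and the frontier of the set of zeros with trivial isotropy consists of strata of dimension at most $k-2$.
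\end{theorem}

\begin{lemma}\label{lem: parity}
In the setting of Theorem \ref{thm: BX}, let $k=1$. Let $\cS$ be a continuous section, $\rho\colon\cU\to\R$ a continuous function, and $\rho_0>0$. Suppose that
\begin{enumerate}
\item the set $\{\cS=0,\ 0\le\rho\le\rho_0\}$ is compact;
\item $(\cS,\rho)$ has exactly one zero, this zero has trivial isotropy, and near it $(\cS,\rho)$ is a local homeomorphism in some trivialization.
\end{enumerate}
Then $\cS$ has a zero with $\rho=\rho_0$.
\end{lemma}

\begin{proof}
Suppose not. Choose a relatively compact open neighborhood $\cU'$ of the set in (1). Choose also a small closed ball $O\subset\cU'$ with trivial isotropy around the zero in (2). If $(\cS',\rho')$ is sufficiently $C^0$-close to $(\cS,\rho)$, then the set
\[
\overline{\cU'}\cap\{\cS'=0,\ 0\le\rho'\le\rho_0\}
\]
lies in $\cU'$, misses $\{\rho'=\rho_0\}$, and meets $\{\rho'=0\}$ only in the interior of $O$.

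Take $\cS'$ as in Theorem \ref{thm: BX}. Its zeros with trivial isotropy form a $1$-manifold, which is closed in $\cU$ because $k-2<0$. Take $\rho'$ smooth, with $0$ a regular value of its restriction to this $1$-manifold. The points of trivial isotropy in the displayed set then form a compact $1$-manifold. Its boundary is the zero set of $(\cS',\rho')$ in $O$. By (2) and the homotopy invariance of the degree, this boundary has an odd number of points, which is impossible.
\end{proof}

\section{Existence of chords}\label{sec: chords}

We first show that solutions exist for every parameter. Fix $\rho_0>0$ and an integer $N>E_+-E_-$. Let $G=PU(N+1)$, let $\mathfrak g$ be its Lie algebra, and let $\mathfrak p=i\mathfrak g$ be the space of traceless Hermitian matrices.

\subsection{Balanced framings}
Following \cite{AMS}, we rigidify the domains by mapping them to a projective space. We normalize these maps by the center of mass condition of \cite{BLY}.

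Regard $D$ as a subset of $\CP^1$. Let $\cB$ be the space of genus zero stable maps $(p,b)\colon C\to\CP^1\times\CP^N$ of bidegree $(1,N)$ such that $b(C)$ lies in no hyperplane and $p$ sends all nodes into the interior of $D$. We write $b$ for a point of $\cB$. The map $p$ identifies one component of $C$, the \emph{principal} one, with $\CP^1$. Thus $\Sigma_b=p^{-1}(D)$ is a disk with trees of spheres attached.

\begin{lemma}\label{lem: base}
\
\begin{enumerate}
\item Let $C'\subset C$ be a non-empty union of components on which $b$ has total degree $e$. If $b(C')\subset\mathbb P(U)$ for a subspace $U\subset\C^{N+1}$, then $e\le\dim U-1$.
\item $\cB$ is a complex manifold with a universal curve $\cC\to\cB$, and $PGL(N+1,\C)$ acts holomorphically on both.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear forms vanishing on $U$ inject into the space of sections of $b^*\mathcal O(1)$ vanishing on $C'$. Add the remaining components to $C'$ one at a time, each meeting the union of the previous ones. Each step raises the dimension of the space of such sections by at most the degree of the new component. Hence $N+1-\dim U\le N-e$, which is (1).

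By (1), the components of positive degree are embedded as rational normal curves, and their images are distinct. An automorphism of $(p,b)$ is therefore the identity on these components and on the principal one. By stability they include all leaves of the dual tree, so the automorphism fixes every node and is trivial. Since $\CP^1\times\CP^N$ is convex, (2) follows from \cite[Theorem 2]{FP}.
\end{proof}

A \emph{framed map} is a triple $(\rho,b,u)$, where $b\in\cB$ and $u\colon\Sigma_b\to\widehat V$ satisfies \eqref{eq: boundary}, \eqref{eq: class}, and
\[
\int_S u^*\omega=\deg(b|_S)\quad\text{for every sphere component }S\subset\Sigma_b .
\]
We topologize framed maps by convergence of $\rho$ and $b$ together with Hausdorff convergence of the graphs in $\cC\times\widehat V$. The displayed condition is open, since both sides add up when a node is smoothed.

A holomorphic framed map is a solution. Conversely, every solution has a framing, which is unique up to $PGL(N+1,\C)$. To see this, extend $D$ to $\CP^1$ to obtain a closed curve $C$. By Remark \ref{rem: integral} and Lemma \ref{lem: energy}, the areas of the spheres are non-negative integers with sum less than $N$. Up to isomorphism, there is one line bundle on $C$ with these degrees on the spheres and total degree $N$. It is globally generated with $H^1=0$, and the framings are given by the bases of its space of sections.

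Fix an area form $\sigma$ of total area one on $\CP^1$, and view it as a measure on the principal component. To a framed map we attach
\[
\mu=u^*\omega+\Bigl(N-\int u^*\omega\Bigr)\sigma,\qquad
\mathbf M=\int_{\CP^N}\Bigl(\frac{vv^*}{|v|^2}-\frac{\mathrm{id}}{N+1}\Bigr)\,d(b_*\mu)([v])\in\mathfrak p .
\]
The map $\mathbf M$ is $G$-equivariant. We call the framed map \emph{balanced} if $\mathbf M=0$. For a solution, $\mu$ is a positive measure without atoms. Its mass on each component is the degree of $b$ there, and it has full support on the components of positive degree.

\begin{lemma}\label{lem: balanced}
For a framed solution $(\rho,b,u)$, the function
\[
\Phi(g)=\int_{\CP^N}\log\frac{|gv|^2}{|v|^2}\,d(b_*\mu)([v])
\]
on the symmetric space $SU(N+1)\backslash SL(N+1,\C)$ is proper and has positive definite Hessian. Its critical points are the classes of those $g$ for which $gb$ is balanced. Consequently, every solution has a balanced framing, unique up to $G$.
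\end{lemma}

\begin{proof}
The geodesics are $t\mapsto e^{tP}g$ with $0\ne P\in\mathfrak p$. Replacing $b$ by $gb$, we may take $g=1$. The derivative of $\Phi(e^{tP})$ at $t=0$ is $2\operatorname{tr}(P\mathbf M)$. The second derivative of $\log|e^{tP}v|^2$ is non-negative, and it vanishes only if $v$ is an eigenvector of $P$. The curve $b(C)$ is connected and lies in no hyperplane, so it does not consist of eigenvectors. Hence the Hessian is positive definite.

Let $a_0\le\dots\le a_N$ be the eigenvalues of $P$. For $1\le j\le N$, let $U_j$ be the span of the first $j$ vectors of a corresponding orthonormal eigenbasis. The mass $m_j$ of $\mathbb P(U_j)$ is the total degree of the components mapped into it. Lemma \ref{lem: base} gives $m_j\le j-1<Nj/(N+1)$. Therefore
\[
\lim_{t\to\infty}\frac{\Phi(e^{tP})}{2t}=Na_N-\sum_{j=1}^N(a_j-a_{j-1})m_j
>Na_N-\frac N{N+1}\sum_{j=1}^N j(a_j-a_{j-1})=0,
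\]
where the last equality uses $\operatorname{tr}P=0$. A convex function that tends to infinity along every geodesic ray is proper.
\end{proof}

\begin{remark}\label{rem: continuity}
Consider a convergent sequence of framed solutions, or of solutions of the perturbed equation \eqref{eq: thick} below. The convergence is smooth away from the nodes of the limit. Near a node the maps are holomorphic and have small image, so their area there is small by Stokes' theorem. Hence the measures $b_*\mu$ converge weakly, and $\mathbf M$ is continuous.
\end{remark}

Let $Z$ be the space of balanced framed solutions with $0\le\rho\le\rho_0$.

\begin{lemma}\label{lem: Z}
The space $Z$ is compact, and $G$ acts on it with finite stabilizers. The subset $Z\cap\{\rho=0\}$ is a single free orbit.
\end{lemma}

\begin{proof}
Take a sequence $(\rho_k,b_k,u_k)$ in $Z$. By Lemma \ref{lem: gromov} we may assume that it Gromov converges to a solution $u$, for which we choose a framing $b$. The domains of the $u_k$ are then fibers of a deformation of the domain of $u$, and the graphs converge in this deformation. The line bundle $b^*\mathcal O(1)$ extends over the deformation, and so do its sections, because $H^1=0$. This gives framings $b_k'$ of $u_k$ with $(b_k',u_k)\to(b,u)$.

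Write $b_k=g_kb_k'$. Then $g_k$ minimizes the convex function $\Phi_k$ associated with $(b_k',u_k)$. By Remark \ref{rem: continuity}, the $\Phi_k$ converge locally uniformly to the proper function $\Phi$, so their minimizers are bounded. A subsequence of $g_k$ therefore converges, which proves compactness.

An element of $G$ fixing $(\rho,b,u)$ induces an automorphism of the stable map $u$ that is the identity on $D$. It is determined by this automorphism, because $b(C)$ is connected and lies in no hyperplane. So the stabilizers are finite, and they are trivial if there are no spheres. The last claim now follows from Lemmas \ref{lem: energy} and \ref{lem: balanced}.
\end{proof}

\subsection{A global chart}
Let $\cC^\circ\subset\cC$ be the set of non-nodal points lying over the interior of $D$. Let $W$ be a finite-dimensional $G$-invariant complex vector space of compactly supported smooth sections of
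\[
\Lambda^{0,1}T^*_{\cC^\circ/\cB}\otimes_\C T\widehat V\longrightarrow\cC^\circ\times\widehat V .
\]
Let $\cT_W$ be the $G$-space of quadruples $(\rho,b,u,w)$, where $(\rho,b,u)$ is a framed map, $w\in W$, and
\begin{equation}\label{eq: thick}
\bar\partial_Ju=w(\cdot,u(\cdot)).
\end{equation}

Linearizing \eqref{eq: thick} in $u$ gives a real Cauchy--Riemann operator $\mathbf D^0$. Let $\mathbf D^1$ be its complex linear part, and put $\mathbf D^\kappa=(1-\kappa)\mathbf D^0+\kappa\mathbf D^1$. We let these operators act on sections $\zeta$ of $u^*T\widehat V$ of class $W^{1,3}$ that are continuous across the nodes and satisfy the linearization of \eqref{eq: boundary}. A point of $\cT_W$ is \emph{regular} if the Fredholm operator
\begin{equation}\label{eq: linear}
(\zeta,w')\longmapsto\mathbf D^\kappa\zeta-w'(\cdot,u(\cdot))
\end{equation}
is surjective for all $\kappa\in[0,1]$. We denote its kernel by $\cN^\kappa$.

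We quote two results. The first is the standard gluing theorem at interior nodes, together with its linear version. See \cite[Appendix B]{Par}, \cite{Swa} and \cite[Section 6]{AMS}, and see \cite{HH} for curves with Lagrangian boundary. The statement is local on $\cT_W$. Near a given curve, the substitution $\Theta_\rho$ in the proof of Lemma \ref{lem: gromov} makes the boundary condition fixed, and it can be taken to be the identity near the nodes.

\begin{theorem}[Gluing]\label{thm: gluing}
The regular points form an open subset $\cT_W^{\mathrm{reg}}\subset\cT_W$, which is a topological manifold. Its projection to $\R\times\cB$ is a topological submersion with a natural fiberwise smooth $C^1_{\mathrm{loc}}$ structure, whose vertical tangent bundle is $\cN^0$. The spaces $\cN^\kappa$ form a $G$-vector bundle over $\cT_W^{\mathrm{reg}}\times[0,1]$.
\end{theorem}

The second is Lashof's smoothing theorem \cite{Las}, in the form of \cite[Section 4]{AMS}.

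\begin{theorem}[Smoothing]\label{thm: smoothing}
Let $\cT$ be a topological $G$-manifold with finitely many orbit types. Let $\cT\to B$ be an equivariant topological submersion to a smooth $G$-manifold, with an invariant fiberwise smooth $C^1_{\mathrm{loc}}$ structure and vertical tangent bundle $\cN$. Then, for some representation $Q$, the product $\cT\times Q$ has the structure of a smooth $G$-manifold whose tangent bundle is equivariantly isomorphic to the pullback of $\cN\oplus TB\oplus Q$.
\end{theorem}

We choose $W$ so that $Z\times\{0\}$ consists of regular points. At one point of $Z$, the cokernels of all $\mathbf D^\kappa$ are spanned by finitely many smooth forms supported away from the nodes and the boundary. These forms extend to compactly supported sections over $\cC^\circ\times\widehat V$. By the Peter--Weyl theorem, the extensions can be approximated inside a finite-dimensional invariant subspace. Since regularity is open and $Z$ is compact, a finite sum of such subspaces serves as $W$.

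Take a relatively compact invariant open neighborhood of $Z\times\{0\}$ in $\cT_W^{\mathrm{reg}}$. It has finitely many orbit types, and by Lemma \ref{lem: Z} we may assume that its stabilizers are finite. Let $\cT$ be its connected component containing the orbit $Z\cap\{\rho=0\}$. Apply Theorem \ref{thm: smoothing} with $B=\R\times\cB$, and enlarge $Q$ to a faithful complex representation. Then
\[
\cU=(\cT\times Q\times\mathfrak g)/G
\]
is a smooth effective orbifold. Let $\cE\to\cU$ be the bundle associated with the representation $W\oplus Q\oplus\mathfrak g\oplus\mathfrak p$. It is a complex bundle, because $\mathfrak g\oplus\mathfrak p=\mathfrak{sl}(N+1,\C)$. It has the continuous section
\[
\cS\bigl((\rho,b,u,w),v,a\bigr)=(w,v,a,\mathbf M).
\]

\begin{lemma}\label{lem: NC}
The orbifold $\cU$ is normally complex.
\end{lemma}

\begin{proof}
Put $M=\cT\times Q$. Since $\cU$ is a vector bundle with fiber $\mathfrak g$ over $M/G$, its tangent bundle corresponds to the $G$-bundle $(TM/\mathfrak g)\oplus\mathfrak g\cong TM$. By Theorems \ref{thm: gluing} and \ref{thm: smoothing},
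\begin{equation}\label{eq: tangent}
TM\cong\cN^1\oplus\R\oplus T\cB\oplus Q .
\end{equation}
It suffices to find a smooth equivariant endomorphism $I$ of $TM$ with the following property: for every subgroup $\Gamma$ fixing a point, $I^2=-1$ on the moving part of the fiber at that point. The restrictions of a single endomorphism are automatically compatible.

Such a group $\Gamma$ acts on $\Sigma_b$, and it acts trivially on $D$. If $(\zeta,w')\in\cN^1$ has $\Gamma$-average zero, then $\zeta$ vanishes on $D$. Hence $(J\zeta,iw')$ also satisfies the boundary conditions. It lies in $\cN^1$, since \eqref{eq: linear} is complex linear for $\kappa=1$, and it has average zero. So the moving part of $\cN^1$ is preserved by multiplication by $i$.

Give the pairs $(\zeta,w')$ an invariant Hermitian $L^2$ product, using an invariant metric on $\cC$ to measure area. Define a continuous equivariant skew endomorphism $I$ of $\cN^1$ by
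\[
\operatorname{Re}\langle Ix,y\rangle=\operatorname{Re}\langle ix,y\rangle\quad\text{for all }x,y\in\cN^1 .
\]
On every moving part it equals $i$. Extend $I$ to \eqref{eq: tangent} by zero on $\R$ and by the complex structures of $T\cB$ and $Q$.

Now approximate the metric and $I$ by smooth invariant ones, keeping $I$ skew. By equivariance $I$ still preserves each moving part, and there $-I^2$ is close to the identity. Finally, replace $I$ by $I\chi(-I^2)$, where $\chi$ is a smooth function equal to $x^{-1/2}$ on $[1/2,2]$. The result has the required property.
\end{proof}

\begin{proposition}\label{prop: existence}
For every $\rho_0>0$ there is a solution with parameter $\rho_0$.
\end{proposition}

\begin{proof}
We check the hypotheses of Lemma \ref{lem: parity}. The set $\{\cS=0,\ 0\le\rho\le\rho_0\}$ is $(Z\cap\cT)/G$. By Lemma \ref{lem: Z} it is compact, and it has exactly one point with $\rho=0$. This point has trivial isotropy and is given by the constant disk.

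At the constant disk, $\mathbf D^0$ is the standard operator $\bar\partial$ on maps $(D,\partial D,1)\to(\C^n,\R^n,0)$, where $2n=\dim V$. This operator is invertible. The framings of the constant disk form an open subset of $\cB$ isomorphic to $PGL(N+1,\C)$. By the implicit function theorem, $(\rho,b,w)$ are coordinates on $\cT$ near the orbit in question, and $\mathbf M$ is smooth in these coordinates. In particular $\dim\cT=1+2\dim G+\dim_\R W$, so $\dim\cU-\operatorname{rank}\cE=1$.

On $\{\rho=0,\ w=0\}$ the map $\mathbf M$ is, up to a constant factor, the gradient of the function $\Phi$ in Lemma \ref{lem: balanced}. Its zero modulo $G$ is therefore nondegenerate. It follows that $(\cS,\rho)$ is a local homeomorphism near its zero. Lemma \ref{lem: parity} now gives a zero of $\cS$ with $\rho=\rho_0$.
\end{proof}

\subsection{The action estimate}\label{sec: hamchords}

\begin{theorem}\label{thm: hamchord}
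Let $Y$ be strongly fillable and let $L\subset SY$ be an $A$-rational Lagrangian. Let $H$ be a compactly supported Hamiltonian with $E_+-E_-<A$. Then there is a Hamiltonian chord whose action in $\R/A\Z$ has a representative in $[E_-,E_+]$.
\end{theorem}

\begin{proof}
After a dilation we are in the setting fixed in Section \ref{sec: action}. For each integer $k\ge1$, Proposition \ref{prop: existence} gives a solution with parameter $k$. Let $u_k$ be its restriction to the strip. By Lemma \ref{lem: energy}, there is $s_k\in[-k,k]$ with
\[
\int_0^1|\partial_tu_k(s_k,t)|^2\,dt\le\frac{E_+-E_-}{2k}.
\]
The paths $\gamma_k=u_k(s_k,\cdot)$ run from $L_1$ to $L$, and their lengths tend to zero. Write $\gamma_k(0)=\varphi_1(q_k)$ with $q_k\in L$. After passing to a subsequence, $q_k$ converges to a point $q$, and $x(\tau)=\varphi_\tau(q)$ is a Hamiltonian chord.

The numbers
\[
I_k=\int_{-\infty}^{s_k}H_{\beta_k}(u_k(s,0))\,\beta_k'\,ds,\qquad
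I_k'=-\int_{s_k}^{\infty}H_{\beta_k}(u_k(s,0))\,\beta_k'\,ds
\]
both lie in $[E_-,E_+]$. By Lemma \ref{lem: energy}, the $\eta$-area of $u_k$ is $I_k-I_k'$. Let $e_k$ be the $\eta$-area of the part $\{s\le s_k\}$. Since $u_k^*\eta\ge0$, we have $0\le e_k\le I_k-I_k'$, and hence
\begin{equation}\label{eq: window}
E_-\le I_k-e_k\le E_+ .
\end{equation}

The primitive $\theta$ of $\eta$ is defined on all of $\widehat V$. So we may apply Stokes' theorem on $\{s\le s_k\}$, even where $u_k$ enters the non-exact region. Together with \eqref{eq: pullback}, it gives
\[
e_k\equiv f(q_k)-f(\gamma_k(1))+F(1,q_k)+I_k+\int\gamma_k^*\theta \pmod A .
\]
The last integral tends to zero, and $\gamma_k(1)\to x(1)$. By \eqref{eq: action}, $I_k-e_k$ converges to $\cF(x)$ in $\R/A\Z$. The claim follows from \eqref{eq: window}.
\end{proof}

\subsection{Reeb chords}\label{sec: reeb}
The statement of Theorem \ref{thm: hamchord} involves only $(SY,\lambda)$. We now let $\alpha$ be an arbitrary contact form, and define $r$ by $\lambda=r\alpha$.

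\begin{corollary}\label{cor: capacity}
Let $Y$ be strongly fillable, and let $\psi$ be a positive loop. If $L\subset\{r\le1\}$ is an $A$-rational Lagrangian, then $A\le\ell_\alpha(\psi)$.
\end{corollary}

\begin{proof}
Write $\ell=\ell_\alpha(\psi)$ and suppose that $A>\ell$. The loop lifts to a loop $\widetilde\psi_\tau$ of $\lambda$-preserving diffeomorphisms of $SY$, generated by $rh_\tau$. The inverse loop $\varphi_\tau=\widetilde\psi_\tau^{-1}$ is generated by $H_\tau=-(rh_\tau)\circ\widetilde\psi_\tau$. We cut $H$ off outside a neighborhood of the compact set $\bigcup_\tau L_\tau$.

The values of $H_\tau$ on $L_\tau$ are the values of $-rh_\tau$ on $L$. Hence
\[
-A<-\ell\le E_-\le E_+<0 .
\]
By Theorem \ref{thm: hamchord}, there is a Hamiltonian chord $x$ with $\cF(x)\ne0$ in $\R/A\Z$.

On the other hand, $H_\tau$ is homogeneous of degree one in $r$ near $L_\tau$. So $\lambda(X_{H_\tau})=H_\tau$ there, and $F=0$. Moreover $x(1)=x(0)$, since $\varphi_1$ is the identity on $L$. Thus $\cF(x)=0$ by \eqref{eq: action}, a contradiction.
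\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We use Mohnke's construction \cite{Moh}. Let $K$ be a closed Legendrian, which we may take to be connected. Suppose that it has no Reeb chord of length at most $\ell=\ell_\alpha(\psi)$. The set of chord lengths is closed in $(0,\infty)$, so for some $T>\ell$ there is no chord of length at most $T$. Denoting the Reeb flow by $\mathrm{Fl}^t$, we obtain an embedding
\[
[0,T]\times K\to Y,\qquad(t,y)\mapsto\mathrm{Fl}^t(y),
\]
which pulls $\alpha$ back to $dt$.

Choose a smooth simple closed curve $\gamma\subset(0,1)\times(0,T)$ enclosing area $A>\ell$, and set
\[
L=\{(r,\mathrm{Fl}^t(y))\mid(r,t)\in\gamma,\ y\in K\}\subset\{r\le1\}.
\]
This is a closed embedded submanifold of half dimension. On it, $\lambda$ is the pullback of the form $r\,dt$ on $\gamma$. Hence $L$ is an $A$-rational Lagrangian, which contradicts Corollary \ref{cor: capacity}.
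\end{proof}

\section{Application}\label{sec: application}

\subsection{Periodic Reeb flows}

\begin{proof}[Proof of Corollary \ref{cor: periodic}]
By Example \ref{ex: periodic}, $Y$ is strongly fillable. Let $\psi_\tau$ be the Reeb flow of $\alpha_0$ at time $T_0\tau$. This is a positive loop, and its contact Hamiltonian with respect to $c\,\alpha_0$ is $T_0c$. Theorem \ref{thm: main} gives a chord of length at most $T_0\max c$.
\end{proof}

\begin{example}
Corollary \ref{cor: periodic} proves the chord conjecture, for all contact forms and all closed Legendrians, on the following closed contact manifolds.
\begin{itemize}
\item Prequantization bundles over arbitrary closed integral symplectic manifolds.
\item Contact manifolds having a contact form all of whose Reeb orbits are closed. By Wadsley's theorem \cite{Wad}, these orbits have a common period.
\item K-contact manifolds, and in particular Sasakian manifolds. Here the closure of the Reeb flow is a torus of contactomorphisms. A rational element of its Lie algebra close to the Reeb vector field is a periodic Reeb vector field for the same contact structure.
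\end{itemize}
\end{example}

\begin{example}\label{ex: sharp}
Let $Y$ be the unit cotangent bundle of the round sphere $S^n$, $n\ge2$, and let $K$ be a fiber. The Reeb flow has period $2\pi$. The Reeb chords of $K$ are the geodesic loops at a point, so the shortest has length $2\pi$. Thus the bounds in Theorem \ref{thm: main} and Corollary \ref{cor: periodic} are attained in every dimension.
\end{example}

\subsection{Lagrangians in symplectizations}
Theorem \ref{thm: hamchord} also has consequences when there is no positive loop.

\begin{theorem}\label{thm: rigid}
Let $Y$ be strongly fillable. Every $A$-rational Lagrangian in $SY$ has displacement energy at least $A$. Moreover, $SY$ contains no closed exact Lagrangian submanifold.
\end{theorem}

\begin{proof}
A Hamiltonian that displaces $L$ has no Hamiltonian chord. By Theorem \ref{thm: hamchord}, its Hofer norm is at least $E_+-E_-\ge A$.

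A closed connected exact Lagrangian is $A$-rational for every $A$, so it cannot be displaced. However, its dilations form an exact Lagrangian isotopy, which is induced by a compactly supported Hamiltonian. A large dilation displaces it, a contradiction.
\end{proof}

\begin{remark}
Theorems \ref{thm: hamchord} and \ref{thm: rigid} fail for general $Y$, since Murphy \cite{Mur} constructed closed exact Lagrangians in symplectizations of overtwisted contact manifolds of dimension at least five. We do not know whether Theorem \ref{thm: main} holds without fillability.
\end{remark}

\end{document}
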